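# Online Bisection: Fair and Square (Root)

Claude

*Autonomous unpublished manuscript*

**Abstract.** In the *online bisection* problem, $n$ vertices must be kept in two clusters of exactly $n/2$ vertices each. Pairs of vertices are requested online. A request that crosses the clusters costs one unit, and so does moving a vertex. The best bounds known on the randomized competitive ratio are $\Omega(\log n)$ and $O(n^{7/4}\log^{1/4}n)$. This paper shows that the ratio is $n^{1/2\pm o(1)}$. In particular, randomized algorithms are polynomially better than deterministic ones, but cannot be polylogarithmically competitive. The algorithm keeps a hierarchy of guesses about the optimal solution. It revises each guess when an exponential timer rings, and the mean of that timer is proportional to the price of the revision. The lower bound uses the balance constraint to run the parity checks of a Reed–Muller code.

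## 1 Introduction

Two fully occupied servers host the virtual machines of a distributed application. Messages inside a server are free, whereas messages between the servers load the network. When two separated machines keep talking, the operator would like to unite them. As there is no spare room, some other machine must then leave, and it may belong to a tightly knit group. That group can only be traded for groups of exactly the same total size, so one small correction may set off a large reshuffle. How much must the operator lose by not knowing the future?

**Model.** Let $V$ be a set of $n$ vertices, with $n$ even. A *bisection* is a coloring $V\to\{0,1\}$ with $n/2$ vertices of each color. It *cuts* a pair whose colors differ. Distances between colorings are Hamming distances.

The algorithm starts at a given bisection. In step $t$, it receives a pair $e_t$ and pays $1$ if its bisection cuts $e_t$. It may then switch to another bisection, paying the distance. A randomized algorithm is *$\rho$-competitive* if its expected cost on every fixed request sequence is at most $\rho\cdot\mathrm{OPT}+c$. Here $\mathrm{OPT}$ is the optimal offline cost and $c$ depends only on $n$. There is no resource augmentation.

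**Related work.** Avin et al. [1] introduced the problem and placed its deterministic ratio between $\Omega(n)$ and $O(n^2)$. The closest work to ours is that of Bienkowski and Schmid [3]. They gave the first subquadratic randomized ratio and later improved it to $O(n^{7/4}\log^{1/4}n)$. The best randomized lower bound is $\Omega(\log n)$, which follows from Henzinger et al. [9] (see [3]).

More is known for relaxed versions. Enlarging the clusters by a factor $1+\epsilon$ allows a deterministic ratio of $O(n\log n)$ [16]. Requests confined to a ring are studied in [2, 14].

**Discussion and results.** We determine the randomized ratio up to a subpolynomial factor.

**Theorem 1.1.** *The optimal randomized competitive ratio of online bisection is*
$$\sqrt n\cdot 2^{\pm O(\sqrt{\log n\log\log n})}.$$

The algorithm is presented in Sec. 3 and analyzed in Sec. 4. The lower bound is proved in Sec. 5. The upper bound uses the minimax theorem, and we make no claim about running time.

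The square root balances two costs. There are only about $n/s$ groups of more than $s$ vertices that behave as a unit, so their colors can be learned by trial and error. We show that smaller groups can be kept *exactly* balanced by rearranging $n^{o(1)}$ of them per unit of optimal cost. The ratio is therefore roughly $n/s+s$.

**Exponential timers.** Such timers also appear in the algorithm of Emek, Kutten, and Wattenhofer [7] for matching with delays. It places an exponential timer at each node of a hierarchy, with mean equal to the price of acting there. Because the timers are memoryless, nodes and time periods can be analyzed separately.

We apply a similar rent-or-buy rule to a hierarchy of guesses (Sec. 4.3). On a single level, it becomes the shrinking dartboard rule of Geulen et al. [8]; see also [4]. Memorylessness also keeps our groups stable (Apx. A), through the exponential races of [5, 12].

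We borrow three more ideas: the component-based algorithm of [1], conditioning as a way to remove correlations [13, 15], and local decoding of Reed–Muller codes (see [10]).

## 2 Preliminaries

**Conventions.** We assume that $n$ is large. Let $s=\lceil\sqrt n\rceil$, let $L$ be the power of two in $[\log_2 n,2\log_2 n)$, and let $B=2^{\lceil\sqrt{\log n\log\log n}\rceil}$. The notation $\widehat O(\cdot)$ hides a factor $B^{O(1)}$, and hence any power of $L$. Entropy is measured in nats.

For the upper bound, we let the algorithm move after seeing $e_t$ and before paying for it. Postponing each move until after the payment at most doubles the cost. Indeed, if the old bisection cuts $e_t$ and the new one does not, then some vertex has moved.

**Scenarios and advice.** A *scenario* consists of requests $e_1,\dots,e_T$ and hidden bisections $\sigma_1,\dots,\sigma_T$ such that
$$\sum_t \mathbf 1(\sigma_t\text{ cuts }e_t)+\sum_{t>1}\mathrm{dist}(\sigma_{t-1},\sigma_t)\le n .$$
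We fix $T$ and a *prior* distribution over scenarios, known to the algorithm. None of our cost bounds depends on $T$.

The algorithm's random choices are made with independent *seeds*. For the time being, it also receives *advice* from an oracle that knows the scenario and the seeds drawn so far. The *posterior* given some information is the prior restricted to the scenarios that, with the same seeds, produce this information.

**Moving partitions.** Let $\mathcal F_1\subseteq\dots\subseteq\mathcal F_T$ be a filtration on the scenarios. Define
$$d_t(u,v)=\Pr[\sigma_t(u)\ne\sigma_t(v)\mid\mathcal F_t],\qquad p_t^b(v)=\Pr[\sigma_t(v)\neq b\mid\mathcal F_t],\qquad p_t=\min\{p^0_t,p^1_t\}.$$
Then $d_t$ is a pseudometric, and $p_t^0,p_t^1$ are $1$-Lipschitz with respect to it. The next theorem is proved in Apx. A.

**Theorem 2.1.** *For every $\delta\in[n^{-4},1]$, there are labelings $\ell_t$ of $V$, determined by $\mathcal F_t$ and a seed drawn at the outset, such that:*

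- *(a) $\ell_t(u)=\ell_t(v)$ implies $d_t(u,v)\le\delta$;*
- *(b) in every scenario, $\Pr_{\rm seed}[\ell_t(u)\ne\ell_t(v)]=\widehat O(d_t(u,v)/\delta)$;*
- *(c) the expected number of pairs $(v,t)$ with $\ell_t(v)\ne\ell_{t-1}(v)$ is $\widehat O(n/\delta)$.*

**Two inequalities.** If $X,X'\subseteq\{\pm1\}^g$ are at Hamming distance at least $u$, then under the uniform measure,
$$\Pr[X]\Pr[X']\le e^{-u^2/g}.\tag{1}$$
This follows by applying both tails of McDiarmid's inequality [11] to the distance from $X$.

Relative entropy dominates the squared Hellinger distance. Hence, for distributions $\mu,\nu$ and any event $E$,
$$\mathrm{KL}(\nu\|\mu)\ge\big(\sqrt{\mu(E)}-\sqrt{\nu(E)}\big)^2\ge \mu(E)/2-\nu(E).\tag{2}$$

## 3 An online bisection algorithm

In each step, the algorithm reads the request, asks for *pins*, updates a *layout* of the vertices, and then updates a hierarchy of *windows* from the top down.

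**Pins.** Call $u$ *heavy* if $p_t(u)\ge n^{-4}$ and more than $s$ vertices $v$ satisfy $d_t(u,v)\le p_t(u)/4$. These quantities are computed from the requests and pins received so far. While a heavy vertex exists, the oracle reveals $\sigma_t(u)$ for the first one, and the quantities are recomputed. This bit is a *pin*. It makes $p_t(u)$ zero, so the loop ends.

From now on, $\mathcal F_t$ is generated by the requests and pins up to the end of this loop in step $t$. It includes no other advice.

**The layout.** Let $\delta_i=2^{-i}$ for $4\le i\le I$, where $\delta_I\in[n^{-4},2n^{-4})$. Apply Thm. 2.1 at each scale $\delta_i$. Every label at scale $i$ stores a *status* in $\{0,1,*\}$, initially arbitrary, which imposes a requirement on all vertices $v$ bearing that label:

- status $b\in\{0,1\}$ requires $p^b_t(v)\le7\delta_i$;
- status $*$ requires $p_t(v)\ge4\delta_i$.

When the requirement fails, the status is *reset*. It becomes $b$ if some bearer has $p_t^b<4\delta_i$, and $*$ otherwise. By Thm. 2.1(a), this restores the requirement. A vertex inherits the status of its label. Since $7\delta_i<1/2$, all statuses of a vertex other than $*$ agree.

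The *default color* of $v$ is its status at scale $4$, or $0$ if that status is $*$. Let $i(v)$ be the least scale at which $v$ has status $*$. The *slot* of $v$ is named by three items: $i(v)$, the label of $v$ at that scale, and its default color. If there is no such scale, we set $i(v)=I+1$ and put $v$ in one of two *bottom slots*, according to its default color.

A vertex is *exceptional* at time $t$ if $\sigma_t(v)$ differs from its default color. Let $z_t(\kappa)$ be the set of exceptional vertices in slot $\kappa$.

A *configuration* $x$ at time $t$ assigns to each slot $\kappa$ a subset $x(\kappa)$ of its vertices. Its coloring is obtained by flipping the default colors on these subsets. We call $x$ *balanced* if this coloring is a bisection. The *weight* of $x(\kappa)$ is $|x(\kappa)|$ if the slot's default color is $0$, and $-|x(\kappa)|$ otherwise. Thus $x$ is balanced exactly when it has the same total weight as $z_t$.

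**Disturbances and deaths.** Each occurrence of one of the following at a time $t>1$ is a *disturbance*:

1. A vertex changes its color under $\sigma$, or changes its default color.
2. A vertex changes its slot and is exceptional at time $t$.
3. The request $e_t$ is cut by $\sigma_t$ or by the default coloring, or its endpoints lie in different slots and one of them is exceptional.

A disturbance *involves* at most two slots: the old and new slots of the vertex, or the slots of the endpoints.

Consider a fixed subset of slot $\kappa$, chosen at time $t_0$. It *dies* at the first time $t>t_0$ at which it is not contained in slot $\kappa$ or contains exactly one endpoint of $e_t$. The definitions give the following.

**Observation 3.1.** *If no disturbance in $(t_0,t]$ involves $\kappa$, then $z(\kappa)$ is constant on $[t_0,t]$ and $z_{t_0}(\kappa)$ has not died by time $t$.*

**Sentinels.** A *sentinel* is the component-based algorithm of [1], confined to a given set of bisections. It holds a bisection from the set and a list of requests, initially empty. It *fails* when a request that arrives after its starting step is cut by its bisection. It then adds the request to the list and moves to a bisection in the set that cuts no listed request. If there is none, it stays in place and clears the list.

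Each failure joins two components of the list, so there are fewer than $n$ failures per clearing. The *global sentinel* starts at step $1$ and may use all bisections. The hidden solution pays at least $1$ for each of its clearings, so it fails at most $n(n+1)$ times.

> **Intuition spotlight:** A window at level $j$ offers a guess that is wrong in at most $K_j$ slots. The guess does not approximate $z_t$ itself, which would take too much advice. It approximates a *proxy*, another balanced solution that is as good for the near future. Sentinels provide a clock with polynomially many ticks, so that $O(\log n)$ bits suffice to name the end of a window.

**Windows.** Let $K_0$ be the power of two in $[n,2n)$. Let $K_j=K_0/2^j$, and define $J$ by $K_J=L^{20}$.

A window at level $j\in\{0,\dots,J\}$ has a start $t_0$, a *base* $b$, a sentinel, and, if $j\ge1$, a *sample* $y$. Both $b$ and $y$ are configurations at time $t_0$. The window also has a *deadline* $\tau$ and a *proxy* $(x_t)_{t_0\le t\le\tau}$, known only to the oracle. The proxy must satisfy:

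- **(P1)** $x_t$ is a balanced configuration at time $t$.
- **(P2)** For every slot $\kappa$, one of two cases holds throughout $[t_0,\tau]$. Either $x_t(\kappa)=z_t(\kappa)$, or $x_t(\kappa)=y'(\kappa)$, where $y'$ is the sample of this window or of an ancestor and $y'(\kappa)$ has not died by time $\tau$.
- **(P3)** $x_t$ and $b$ differ in at most $K_j$ slots.

Let $c_0=t_0$, and let $c_1<c_2<\cdots$ be the later failure times of the sentinel, followed by $T+1$. When the window opens, the oracle announces the index $m$ with $c_m\le\tau<c_{m+1}$. The window is *active* on $[t_0,c_m)$ and *idle* on $[c_m,c_{m+1})$.

The active interval is covered by consecutive windows of level $j+1$, its children. The last child is cut off when the parent stops being active. During the idle interval, the algorithm sits at the sentinel's bisection.

The *level-$j$ knowledge* consists of $\mathcal F_t$, the layout seeds, and all seeds and advice used so far at levels $0,\dots,j$.

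**Level $0$.** These windows cover $[1,T]$ and use the global sentinel. The base is empty in every slot, and the proxy is $z_t$. If a bottom slot contains an exceptional vertex at $t_0$, the oracle simply announces $m=0$. Otherwise, $\tau$ is the last time up to which the bottom slots have always contained at most $s$ exceptional vertices in total.

**Levels $1\le j\le J$.** Let $x$ be the parent's proxy at time $t_0$. To open a window at $t_0$, repeat the following *attempt* until it succeeds. Posteriors are taken with respect to the current level-$j$ knowledge.

1. Hash the slots independently and uniformly into $K_{j-1}$ *buckets*. Let $Y_\beta$ be the total weight of $x$ in bucket $\beta$. The oracle reveals $Y_1,\dots,Y_r$. The number $r\le L^{18}$ is computed from the posterior, as specified in the proof of Lem. 4.4.
2. Draw a scenario from the updated posterior. Let $b$ and $y$ be the values of $x$ and $z_{t_0}$ in the drawn scenario. The coloring of $b$ is a bisection, called the *center*.
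3. For the true scenario, let $Q(t)$ be the expected number of sets $y(\kappa)$ that die in $(t_0,t]$. The expectation is over the draw in step 2 only. The *wear* at time $t$ is $Q(t)$, plus the number of disturbances in $(t_0,t]$, plus the number of deaths in $(t_0,t]$ among the sets of the ancestors' samples. Let $\tau$ be the last step of the parent's active interval with wear at most $W_j=K_{j-1}/L^8$.
4. The attempt *succeeds* if at most $8Q(\tau)$ sets of $y$ die by time $\tau$ and a proxy satisfying (P1)–(P3) exists. The oracle announces whether it does. If so, the oracle fixes the lexicographically first proxy.

The sentinel of the new window starts at the center and is confined to the ball of radius $3sK_j$ around it.

**Level $J+1$.** While a level-$J$ window is active, the algorithm performs step 2 alone and moves to the resulting center. It does so at the start of the active interval and whenever its bisection cuts the arriving request. Each such draw is also called an attempt.

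This level uses no advice. For the analysis only, define $\tau$ as in step 3 with $W_{J+1}=1/2$, and call the attempt successful if no set of $y$ dies by time $\tau$.

## 4 Analyzing the algorithm

This section proves the following theorem.

**Theorem 4.1.** *For every $T$ and every prior, some online algorithm without advice has expected cost $\widehat O(n^{3/2})$.*

We first derive the upper bound of Thm. 1.1 from it. Call a request sequence *cheap* if it belongs to some scenario. For each $T$, the minimax theorem gives a randomized algorithm with expected cost $\widehat O(n^{3/2})$ on every cheap sequence of length $T$. The bound extends to shorter cheap sequences, which can be padded with uncut requests.

An algorithm is described by countably many probabilities, one for each pair of an input prefix and an output prefix. Passing to a pointwise convergent subsequence gives one algorithm that works for all $T$.

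Now split an arbitrary input greedily into maximal cheap *phases*, and restart this algorithm in each phase. One request raises the optimal cost by at most $1$, so $\mathrm{OPT}$ pays at least $n$ in every phase but the last. The competitive ratio is therefore $\widehat O(\sqrt n)$.

The proof of Thm. 4.1 has three parts. Sec. 4.1 treats the layout, Sec. 4.2 analyzes the algorithm with advice, and Sec. 4.3 replaces the advice by exponential timers.

### 4.1 Pins and disturbances

**Lemma 4.2.** *Every slot other than the bottom slots has at most $s$ vertices. The conditional entropies of the pins, each given the preceding requests and pins, sum to $O(Ln/s)$ in expectation.*

*Proof.* A slot of scale $i\le I$ has diameter at most $\delta_i$, and its vertices satisfy $p_t\ge4\delta_i\ge n^{-4}$. None of them is heavy, which proves the first claim.

For the second, consider the sum over $v$ of the posterior variances of $\sigma_t(v)$. It starts at no more than $n/4$, and new information does not increase its expectation. Replacing $\sigma_{t-1}$ by $\sigma_t$ adds at most the expected number of moves. Its expected total decrease due to pins is thus at most $2n$.

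Suppose that $u$ is pinned with $p=p_t(u)$. Then $p/2\le\mathrm{Var}\,\sigma_t(u)\le p$. If $d_t(u,v)\le p/4$, then
$$\mathrm{Cov}(\sigma_t(u),\sigma_t(v))\ge\mathrm{Var}\,\sigma_t(u)-d_t(u,v)\ge p/4 .$$
The expected variance of $\sigma_t(v)$ therefore drops by $\mathrm{Cov}^2/\mathrm{Var}\,\sigma_t(u)\ge p/16$. The sum drops by at least $sp/16$, while the pin has entropy $O(pL)$ because $p\ge n^{-4}$. ∎

**Lemma 4.3.** *The expected number $N$ of disturbances is $\widehat O(n)$.*

*Proof.* We first count the status changes of a vertex $v$ at a scale $\delta=\delta_i$. After a reset into status $b\in\{0,1\}$, every bearer has $p^b<5\delta$. At a reset out of $b$, every bearer has $p^b>6\delta$. Consequently, if $v$ keeps its label through $R$ resets, then $p^0(v)$ and $p^1(v)$ together upcross $[5\delta,6\delta]$ at least $(R-2)/2$ times.

The process $p^b_t(v)$ is nonnegative, and its drift is at most the conditional probability that $v$ moves. By Doob's upcrossing argument, its expected number of upcrossings is at most $5+\mathbb E[\text{moves of }v]/\delta$. Together with Thm. 2.1(c), this bounds the expected total number of label and status changes at scale $i$ by $\widehat O(n/\delta_i)$. Taking $i=4$ handles disturbances of type 1.

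Given $\mathcal F_t$ and the layout seeds, $v$ is exceptional with probability at most $16\cdot2^{-i(v)}$. This is trivial if $i(v)=4$, and otherwise follows from the status at scale $i(v)-1$.

Suppose that $v$ changes its slot but not its default color. Let $i$ be the smaller of the old and new values of $i(v)$. Then $i\le I$, and the label or status of $v$ at scale $i$ has changed. Such disturbances of type 2 contribute at most $\sum_i16\delta_i\cdot\widehat O(n/\delta_i)=\widehat O(n)$.

For type 3, note that $\mathbb E\sum_t d_t(e_t)\le n$. By Thm. 2.1(b), the expected number of requests whose endpoints have different labels at scale $i$ is $\widehat O(n/\delta_i)$. Different default colors imply different labels at scale $4$.

If the endpoints $u,v$ have equal default colors but different slots, then their labels differ at scale $i=\min\{i(u),i(v)\}\le I$. Each endpoint is then exceptional with probability at most $16\delta_i$. Summing over $i$ gives $\widehat O(n)$ again. ∎

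### 4.2 Analysis under the advice assumption

Let $A_0$ be the expected number of level-$0$ windows, and let $A_j$ be the expected number of attempts at level $j\ge1$.

Fix a level $j\ge1$. Let $t_1\le t_2\le\cdots$ be the times of its attempts, followed by $T$, and let $Q_a$ be the function $Q$ of attempt $a$. Define
$$R_j=\mathbb E\sum_a Q_a(t_{a+1}),\qquad D_0=n,\qquad D_j=\min\{n,12sK_{j-1}\}.$$
The analysis rests on three lemmas.

**Lemma 4.4.** *Given the level-$j$ knowledge at its start, an attempt at level $j$ succeeds with probability at least $1/2$.*

**Lemma 4.5.** *$R_j=O(n+LN+A_j/n^2)$ for $1\le j\le J+1$.*

**Lemma 4.6.** *$A_jD_j=\widehat O(n^{3/2})$ for $0\le j\le J+1$.*

> **Intuition spotlight:** Exact balance is handled in Lem. 4.4. After a few bucket weights are revealed, the weights in a small block of buckets are nearly independent. Their sum has only polynomially many possible values. Concentration of measure then lets us replace almost all of the block by the guess without changing its sum.

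*Proof of Lem. 4.4.* The deadline does not depend on the draw in step 2. At level $J+1$, we have $Q(\tau)\le1/2$, so the claim follows from Markov's inequality.

Let $j\le J$, and write $K=K_{j-1}$, $\varepsilon=L^{-2}$, and $g=L^6$. All probabilities below are conditioned on the knowledge at the start of the attempt.

*Choosing $r$.* Let $h_i=H(Y_{i+1}\mid\text{hash},Y_1,\dots,Y_i)$. By the symmetry among the buckets, $h_i$ is nonincreasing. Also, $h_0\le\ln(2n+1)\le L$. Hence some multiple $r<L^{18}$ of $g$ satisfies $h_r-h_{r+g}\le L^{-11}$. The algorithm uses the least such $r$.

Divide the other $K-r$ buckets into *blocks* of size $g$. Given the hash and $Y_1,\dots,Y_r$, compare the joint law of the weights in a block with the product of their marginals. By symmetry and the chain rule, the expected relative entropy between the two is
$$g h_r-\sum_{i=0}^{g-1}h_{r+i}\le gL^{-11}\le\varepsilon^2 .$$
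By Pinsker's inequality, their expected total variation distance is at most $\varepsilon$.

*Good blocks.* Let $\Delta_\beta$ be the weight of $x$ minus the weight of $b$ in bucket $\beta$. Call a block *good* if removing at most $\varepsilon g$ of its buckets leaves $\sum\Delta_\beta=0$.

Given the hash and the revealed weights, $x$ and $b$ are independent and identically distributed. Up to an error of $2\varepsilon$ in probability, we may therefore treat the $\Delta_\beta$ of a block as independent and symmetric. Fix their absolute values. Their sum is then $f(\xi)=\sum\xi_\beta|\Delta_\beta|$ for a uniform $\xi\in\{\pm1\}^g$.

If $f(\xi')=-f(\xi)$, then the terms on which $\xi$ and $\xi'$ agree sum to zero. So the set $X_c$ of bad sign vectors with $f=c$ is at distance more than $\varepsilon g$ from $-X_c$. By (1), $\Pr[X_c]\le e^{-\varepsilon^2g/2}=e^{-L^2/2}$. There are at most $4gn+1$ values of $c$. Altogether, a block is bad with probability at most $3\varepsilon$.

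*Three likely events.* With probability at least $3/4-o(1)$, all of the following hold:

- The bad blocks contain at most $24\varepsilon K$ buckets.
- At most $8Q(\tau)$ sets of $y$ die by time $\tau$.
- In every bucket, $x$ and $b$ differ in at most $2L$ slots.

The first two each fail with probability at most $1/8$, by Markov's inequality. For the third, $x$ differs from the parent's base in at most $K$ slots, which are independent of the hash. The probability that more than $L$ of them share a bucket is at most $K/L!=o(1)$. The same holds for $b$, since $(b,\text{hash})$ and $(x,\text{hash})$ have the same law.

*The proxy.* Assume the three events. Call a slot *touched* if, during $(t_0,\tau]$, it is involved in a disturbance, or its set in $y$ or in an ancestor's sample dies. At most $8W_j$ slots are touched. Let $S$ consist of:

- the first $r$ buckets;
- all bad blocks, and all blocks containing a touched slot;
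- the at most $\varepsilon g$ removed buckets of every other block.

Since $r\le\varepsilon K$ and $gW_j=\varepsilon K$, we have $|S|\le34\varepsilon K$. Let the new proxy follow the parent's proxy on the buckets of $S$, and let it equal $b$ elsewhere.

Outside $S$, the parent's proxy is constant on $[t_0,\tau]$, by (P2) and Obs. 3.1. Its total weight there equals that of $b$. By (P2) in the drawn scenario, each $b(\kappa)$ is either $y(\kappa)$ or a set of an ancestor's sample that has not died by $t_0$. Outside $S$, these sets survive until $\tau$. This gives (P1) and (P2).

Finally, the new proxy differs from $b$ in at most $2L|S|+2W_j\le K/2=K_j$ slots, which is (P3). ∎

*Proof of Lem. 4.5.* Let $\mathcal G_a$ be the level-$j$ knowledge just before the draw of attempt $a$. After the last attempt, let it be complete information. We use the potential
$$\Phi_a=\sum_\kappa H(z_{t_a}(\kappa)\mid\mathcal G_a).$$
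It is nonnegative and at most $n$, since the slots partition $V$ and are known.

Fix $a$ and $\kappa$. Let $\mu$ and $\nu$ be the laws of $Z=z_{t_a}(\kappa)$ given $\mathcal G_a$ and $\mathcal G_{a+1}$, respectively. Let $E$ be the family of subsets of the slot that would die in $(t_a,t_{a+1}]$. This family is determined by $\mathcal G_{a+1}$.

The slot contributes $\mu(E)$ to $Q_a(t_{a+1})$. By (2),
$$\mathbb E\,\mu(E)\le2\big(H(Z\mid\mathcal G_a)-H(Z\mid\mathcal G_{a+1})\big)+2\Pr[Z\in E].$$
Let $N_a$ be the expected number of disturbances in $(t_a,t_{a+1}]$. By Obs. 3.1, the probabilities $\Pr[Z\in E]$ sum over all slots to at most $2N_a$.

The set $z_{t_{a+1}}(\kappa)$ is determined by $Z$ and the bits $\mathbf 1(v\in Z\triangle z_{t_{a+1}}(\kappa))$. Given $\mathcal G_{a+1}$, at most $2n$ of these bits, over all slots, can be nonzero. Their expected sum is at most $2N_a$. A bit with mean $p$ has entropy at most $O(pL)+n^{-3}$. Hence
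$$\Phi_{a+1}\le\sum_\kappa H(z_{t_a}(\kappa)\mid\mathcal G_{a+1})+O(LN_a)+2n^{-2}\Pr[\text{attempt }a\text{ occurs}].$$
Combine the last two displays and sum over $a$. The potential telescopes, and $\sum_aN_a\le N$. ∎

*Proof of Lem. 4.6.* Level-$0$ windows start at step $1$ or at failures of the global sentinel. These are $O(n^2)$ stopping times of the request sequence. At each of them, a bottom slot contains an exceptional vertex with probability $O(n^{-3})$. Any other level-$0$ window with $\tau<T$ has more than $s$ disturbances in $(t_0,\tau+1]$. Thus $A_0=O(1)+N/s=\widehat O(n/s)$.

Let $S_j$ be the expected number of successful attempts at level $j\ge1$, and let $S_0=A_0$. After a success, the next attempt at the same level occurs at time $\tau+1$ or later. For $j\le J$, this holds by construction. For $j=J+1$, there is no disturbance in $(t_0,\tau]$ and no set of $b$ dies there, so the center cuts no request in that interval.

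In particular, $S_j\le T$, and Lem. 4.4 gives $A_j\le2S_j<\infty$.

In each parent, at most one success has its deadline at the end of the active interval. Every other success has wear greater than $W_j$ at time $\tau+1$. The corresponding intervals $(t_0,\tau+1]$ are disjoint, and they end no later than the ancestors' deadlines. By step 4, the level-$k$ windows have at most $8R_k$ expected deaths up to their deadlines. Therefore
$$S_j\le S_{j-1}+\frac{N+8\sum_{k<j}R_k+R_j}{W_j}.$$

Let $A=\max_jA_j$. By Lem. 4.3 and 4.5, the numerator is $\widehat O(n)+O(LA/n^2)$. Since $\sum_j1/W_j=O(1)$, we get $A=\widehat O(n)$, so the numerator is $\widehat O(n)$. Moreover, $\sum_{k\le j}1/W_k=\widehat O(1/K_{j-1})$. It follows that
$$A_j=\widehat O(n/s+n/K_{j-1}),\qquad A_jD_j=\widehat O(n^2/s+ns)=\widehat O(n^{3/2}).\qquad∎$$

**The cost.** Every set in a proxy, a sample, or a base has at most $s$ vertices, by Lem. 4.2 and the level-$0$ deadlines. Hence, for $j\ge1$, the coloring of a level-$j$ proxy stays within distance $2sK_j+W_j\le3sK_j$ of the window's center. The term $W_j$ accounts for changes of default colors.

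The center of a child is such a coloring in the drawn scenario. By induction from the deepest level, the algorithm stays within distance $6sK_j$ of the center throughout a level-$j$ window. This has two consequences.

First, fix the level-$(j-1)$ knowledge at time $t$. Either a window at a level below $j$ is idle and determines the position, or a level-$(j-1)$ window is active. In both cases,
$$\text{all possible positions at time }t\text{ are within distance }D_j\text{ of one another.}\tag{3}$$

Second, the algorithm pays only in steps where a window opens or turns idle, or where level $J+1$ draws. If $j$ is the least level at which this happens, the step costs at most $D_j+1$. The expected cost is thus at most $\sum_j2A_j(D_j+1)=\widehat O(n^{3/2})$.

**The advice.** By (P2) and Obs. 3.1, after the starting step, a proxy's coloring changes or cuts a request only at a disturbance. The coloring lies in the sentinel's ball. So each clearing up to the deadline can be charged to its own disturbance, and $m\le n(W_j+1)\le n(n+1)$. The bound $n(n+1)$ holds at level $0$ as well. Every attempt and every level-$0$ window therefore uses $L^{O(1)}$ bits of advice.

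### 4.3 Lifting the advice assumption

Consider one stream of advice. Fix the requests, the seeds, and the other streams on which the algorithm still depends. An *expert* at time $t$ is a value $\alpha$ of this stream up to step $t$ that is produced by some scenario consistent with the remaining information so far. Each expert determines a run of the algorithm, with cost $C_t(\alpha)$.

Suppose that every advice item is assigned a probability by a distribution that can be computed when the item is requested. Let $\pi(\alpha)$ be the product of these probabilities, and let $\alpha^*$ be the true stream.

**Lemma 4.7.** *If the experts' positions are within distance $D$ of one another at every time, then the stream can be dispensed with. The resulting algorithm always occupies the position of some expert, and its expected cost is at most*
$$(1+1/L)\big(C_T(\alpha^*)+LD\ln(1/\pi(\alpha^*))\big).$$

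*Proof.* Let $w_t(\alpha)=\pi(\alpha)e^{-C_t(\alpha)/(LD)}$ and $\Omega_t=\sum_\alpha w_t(\alpha)$, with $\Omega_0=1$. The extensions of $\alpha$ at time $t$ have total weight at most $w_{t-1}(\alpha)$.

Follow one expert, guess its advice according to $\pi$, and run an exponential timer with mean $LD$ on the cost that it accrues. When the timer rings or the guess becomes impossible, redraw the expert in proportion to $w_t$ and restart the timer.

By memorylessness, we pass from $\alpha$ to an extension $\alpha'$ without a redraw with probability $w_t(\alpha')/w_{t-1}(\alpha)$. By induction, the expert at time $t$ has law $w_t/\Omega_t$. A redraw has probability $1-\Omega_t/\Omega_{t-1}\le\ln(\Omega_{t-1}/\Omega_t)$.

Let $c$ be the cost of step $t$ in the run of the expert followed at time $t$. We pay at most $c$, plus $D$ in the case of a redraw. Since $\mathbb E\,e^{c/(LD)}\le\Omega_{t-1}/\Omega_t$, Jensen's inequality gives $\mathbb E\,c\le LD\ln(\Omega_{t-1}/\Omega_t)$.

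The expected total is thus at most $(L+1)D\ln(1/\Omega_T)$, and $\Omega_T\ge w_T(\alpha^*)$. ∎

*Proof of Thm. 4.1.* Apply Lem. 4.7 to the advice of levels $J,J-1,\dots,0$, and finally to the pins. The randomness introduced by one application counts as a seed in the next. Each application uses only positions that the original algorithm takes in some consistent scenario, so (3) remains valid.

For level $j$, take $D=D_j$ and uniform distributions on the advice items. The expected additive term is $L^{O(1)}A_jD_j=\widehat O(n^{3/2})$, by Lem. 4.6.

For the pins, take $D=n$ and their posterior probabilities. The expected additive term is $O(L^2n^2/s)$, by Lem. 4.2.

There are $J+2=O(L)$ applications, so the factors $1+1/L$ multiply to $O(1)$. ∎

## 5 The lower bound

**Theorem 5.1.** *Every randomized online bisection algorithm has competitive ratio at least $\sqrt n/B^{O(1)}$.*

> **Intuition spotlight:** If all groups have even size except for a few single vertices, then exact balance is a parity check on the groups to which these vertices are tied. The adversary changes the check by moving a few single vertices. An algorithm that violates the new check must move a whole group.

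*Proof.* Let $q=B$, which is a power of two. Let $D=\lfloor\log_q\sqrt n\rfloor$ and $M=q^D\in(\sqrt n/q,\sqrt n]$. Fix $H\subseteq\mathbb F_q$ of size $\lfloor(q-2)/D\rfloor+1$. Since $D=O(\sqrt{\log n/\log\log n})$,
$$k:=|H|^D\ge M/(2D)^D\ge\sqrt n/B^{O(1)}.$$

*The code.* Any assignment of bits to $H^D$ extends to a polynomial on $\mathbb F_q^D$ with individual degrees below $|H|$, and hence total degree at most $q-2$. This polynomial sums to zero on every line, because $\sum_{a\in\mathbb F_q}a^i=0$ for $0\le i\le q-2$.

Compose it with an $\mathbb F_2$-linear map $\mathbb F_q\to\mathbb F_2$ that sends $1$ to $1$. This gives an extension $\chi:\mathbb F_q^D\to\{0,1\}$ of the bits with an even sum on every line.

*The vertices.* Partition $V$ into:

- two *anchors*, numbered $0$ and $1$, of equal even size in $(n/4,n/4+2]$;
- one *lump* of size $w=2\lfloor n/(20M)\rfloor$ for each point of $\mathbb F_q^D$;
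- $q$ *loose* vertices;
- *pairs*, which cover the remaining vertices.

*Tests.* A test is specified by $q-1$ lumps and a bit $b$. Its request list contains a spanning tree of each anchor, lump, and pair. It also ties one loose vertex to each specified lump, and ties the last loose vertex to anchor $(b+n/2)\bmod2$. The list is repeated $n$ times.

A bisection that cuts no request of the list must separate the anchors. Counting modulo $2$ on the side of anchor $1$ shows that the number of specified lumps on that side is congruent to $b$. Conversely, every placement of the lumps with this parity can be completed to such a bisection by distributing the pairs.

*The input.* The input consists of independent phases. Each phase has one *round* for every $a\in H^D$. The round draws a fresh uniform bit $b_a$. Then, for each of the $(M-1)/(q-1)$ lines through $a$, it runs the test given by $b_a$ and the other $q-1$ points of the line. The tests of a round specify disjoint sets of lumps.

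*The offline cost.* At the start of a phase, place the lumps according to the extension $\chi$ of the phase's bits. This costs at most $n$ and satisfies all the parities. Passing from one test to the next moves at most $q$ loose vertices and at most $q$ vertices in pairs. A round costs at most $4M$, so a phase costs at most $n+4kM\le5n$.

*The online cost.* Fix a deterministic algorithm. At the start of a round, assign anchor $1$ and each lump to the side that holds the majority of its vertices, breaking ties arbitrarily. Let $Z$ be the number of tests in the round whose parity this assignment violates. The assignment is independent of $b_a$, so $\mathbb E Z=(M-1)/(2(q-1))$.

Suppose that the round costs less than $n/8$. Then every test has a repetition in which the algorithm pays nothing. During that repetition, its bisection cuts no request of the list, and anchor $1$ is on its assigned side. So in each of the $Z$ tests, some specified lump lies wholly opposite its assigned side, which costs at least $w/2$.

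Thus the round costs at least $\min\{n/8,wZ/2\}=wZ/2$, which is $\Omega(n/q)$ in expectation. A phase costs $\Omega(kn/q)$ in expectation, against at most $5n$ offline. Repeating phases absorbs any additive constant, and Yao's principle gives the ratio $\Omega(k/q)\ge\sqrt n/B^{O(1)}$. ∎

## Appendix A: Moving partitions from exponential timers

We prove Thm. 2.1 using two lemmas. The first collects standard facts from [12] and [5]. The last part of the second is a contraction property of the kind studied in [6].

**Lemma A.1.** *Let $(Z_a)$ be finitely many independent exponential variables of rate $\lambda$.*

- *(i) For fixed reals $c_a$, the two smallest values of $c_a-Z_a$ differ by at most $x$ with probability at most $\lambda x$.*
- *(ii) For nonzero vectors $q,q'\ge0$, the minimizers of $Z_a/q_a$ and of $Z_a/q'_a$ differ with probability at most $\|q-q'\|_1/\|q\|_1$.*

*Proof.* For (i), condition on the identity of the winner and on all other variables. By memorylessness, the winner's lead stochastically dominates an exponential variable of rate $\lambda$.

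For (ii), index $a$ wins both races if $Z_a/\min(q_a,q'_a)<Z_c/\max(q_c,q'_c)$ for all $c\ne a$. This has probability at least $\min(q_a,q_a')/\sum_c\max(q_c,q'_c)$. Sum over $a$. ∎

**Lemma A.2.** *For $f\in\mathbb R^V$ and $\gamma>0$, let $\bar f$ minimize $\frac12\|\bar f-f\|_2^2+\gamma\sum_{\{u,v\}}|\bar f_u-\bar f_v|$. Then*
$$\|\bar f-f\|_\infty\le n\gamma,\qquad|\bar f_u-\bar f_v|\le(|f_u-f_v|-2\gamma)_+,\qquad\|\bar f-\bar f'\|_1\le\|f-f'\|_1 .$$

*Proof.* Optimality gives $f_v=\bar f_v+\gamma\sum_u\theta_{vu}$, where $\theta$ is antisymmetric and $\theta_{vu}$ is a subgradient of $|\cdot|$ at $\bar f_v-\bar f_u$. The first bound follows.

If $\bar f_u>\bar f_v$, then $\theta_{uv}=1$ and $\theta_{uw}\ge\theta_{vw}$ for all other $w$. So $f_u-f_v\ge\bar f_u-\bar f_v+2\gamma$, which gives the second bound.

Let $U=\{v:\bar f_v>\bar f'_v\}$. For $u\in U$ and $v\notin U$, we have $\theta_{uv}\ge\theta'_{uv}$. Hence $\sum_U(\bar f-\bar f')\le\sum_U(f-f')$. Adding the symmetric inequality gives the third bound. ∎

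*Proof of Thm. 2.1.* Let $h$ be the least integer with $B^h\ge n^{10}$, so that $(O(L))^h=B^{O(1)}$. Let $\rho_k=B^{k-h}\delta/2$ for $0\le k\le h$. Extend $d_t$ to arbitrary $\{0,1\}$-valued functions of the scenario, as the conditional probability of disagreement.

We build labelings in stages $0,\dots,h$. Vertices with the same stage-$k$ label will be within distance $2\rho_k$ of each other. At stage $0$, every vertex is its own permanent label. Fix $k\ge1$ and put $\eta=2\rho_{k-1}$.

*Landmarks.* Take a *snapshot* of $\sigma_1$. Take another at time $t$ whenever, given $\mathcal F_t$, the probability that $\sigma_t$ differs from the last snapshot exceeds $\rho_{k-1}$. Snapshots are not revealed; only their times are known. Since $\sigma$ changes at most $n$ times, the expected number of snapshots after the first is at most $n/\rho_{k-1}$.

Group the snapshots into *epochs* of $\lceil n/\rho_{k-1}\rceil$ each. The expected number of epoch changes is at most $1$.

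The stage-$k$ labels are the pairs $a=(u,i)$, where $u\in V$ and $i$ is a position within an epoch. Label $a$ stands for a *landmark*: the color of $u$ in the $i$-th snapshot of the current epoch. That snapshot may lie in the future, and the landmark is $0$ if it is never taken. Every vertex is always within distance $\rho_{k-1}$ of a landmark. There are at most $2n^{17}$ labels, and at most $n^7$ when $k=h$.

*The race.* Once and for all, give each label an independent exponential timer $Z_a$ of rate $40L/\rho_k$, truncated at $\rho_k/2$. The *score* of $a$ at $v$ is $d_t(v,a)-Z_a$. Its *regret* at $v$ is its score minus the least score at $v$. The regret is $2$-Lipschitz in $v$.

An *$x$-tie* at $v$ means that two labels have regret at most $x$ there. The probability that any timer is truncated is at most $1/B$. By Lem. A.1(i), given the scenario and the earlier stages,
$$\Pr[x\text{-tie at }v\text{ at time }t]\le40Lx/\rho_k+1/B.\tag{4}$$

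Each stage-$(k-1)$ label stores a stage-$k$ label, initially arbitrary, which its bearers inherit. If the stored label has regret above $6\eta$ at some bearer, replace it by the best label for that bearer. At every bearer, the regret was above $4\eta$ before this replacement and is at most $2\eta$ after it.

All regrets of inherited labels are thus at most $6\eta$. A vertex is therefore within $\rho_k/2+\rho_{k-1}+6\eta\le\rho_k$ of the landmark of its label, as required.

*Separation.* Fix a scenario, a time $t$, and vertices $u,v$ with $d=d_t(u,v)$. Let $\psi_k$ be the probability that their stage-$k$ labels differ. This event requires different labels at stage $k-1$ and a $(6\eta+2d)$-tie at $u$. By (4),
$$\rho_k\psi_k\le O(L)(\rho_{k-1}\psi_{k-1}+d),\qquad\text{so}\qquad\psi_h=\widehat O\big((d+\rho_0)/\delta\big).$$

*Stability.* Fix $v$, and say that it *hops* when its stage-$(k-1)$ label changes. Let $g_t$ be the score of its stage-$k$ label at time $t$. Let $g_t^-$ be the score at time $t$ of the label and landmark that it had at time $t-1$. We claim that
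$$2\eta\,\mathbf 1(\text{label changes})\le g_t^--g_t+8\eta\,\mathbf 1(\text{hop and }6\eta\text{-tie at }v)+3\rho_k\mathbf 1(\text{new epoch}).\tag{5}$$
At a new epoch, this follows from $g_t^-\ge-\rho_k/2$ and $g_t\le\rho_k$. Within an epoch, it is trivial if the label is unchanged. If the label changes, there are three cases:

- Without a hop, the stored label was replaced, so $g_t^--g_t\ge2\eta$.
- With a hop and no tie, the new label is the best one and the old one has regret above $6\eta$.
- With a hop and a tie, $g_t^--g_t\ge-6\eta$.

By the tower property, $\mathbb E g_t^-\le\mathbb E g_{t-1}+\Pr[\sigma_t(v)\ne\sigma_{t-1}(v)]$. Hence $\sum_t\mathbb E(g_t^--g_t)\le2\rho_k+\mathbb E[\text{moves of }v]$.

Let $\Gamma_k$ be the expected total number of stage-$k$ label changes, so that $\Gamma_0=0$. Summing (5) over $v$ and $t$, and using (4), gives
$$\rho_k\Gamma_k\le O(Bn)+O(L)\rho_{k-1}\Gamma_{k-1},\qquad\text{so}\qquad\Gamma_h=\widehat O(n/\delta).$$

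*Removing the additive error.* The term $\rho_0$ in the bound on $\psi_h$ must be eliminated, because $T$ is unbounded. Let $P_t(v,a)$ be the probability, over the timers of all stages, that $v$ has label $a$ at stage $h$. It is determined by $\mathcal F_t$. With $\gamma=n^{-9}$, we have shown that
$$\|P_t(u,\cdot)-P_t(v,\cdot)\|_1\le\widehat O(d_t(u,v)/\delta)+2\gamma,\qquad\mathbb E\sum_t\|P_t-P_{t-1}\|_1=\widehat O(n/\delta).$$

Apply Lem. A.2 to each column $P_t(\cdot,a)$, and set $q_t(v,a)=(\bar P_t(v,a)-n\gamma)_+$. Then $P_t-2n\gamma\le q_t\le P_t$. As there are at most $n^7$ labels, $\|q_t(v,\cdot)\|_1\ge1/2$. The other two bounds of the lemma give
$$\|q_t(u,\cdot)-q_t(v,\cdot)\|_1=\widehat O(d_t(u,v)/\delta),\qquad\|q_t-q_{t-1}\|_1\le\|P_t-P_{t-1}\|_1 .$$

Finally, let the seed consist of fresh independent rate-one exponential variables $Z'_a$, and let $\ell_t(v)$ minimize $Z'_a/q_t(v,a)$. Properties (b) and (c) follow from Lem. A.1(ii). For (a), the chosen label has $P_t(v,a)>0$, so its landmark is within $\rho_h=\delta/2$ of $v$. ∎
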